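\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.3em}
\newcommand{\one}{\mathbf 1}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Hh}{\mathbb H}
\newcommand{\cU}{\mathscr U}
\newcommand{\cV}{\mathscr V}
\newcommand{\cW}{\mathscr W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}

\title{Close Divisors of Integers:\\ The Critical Window and the Density Exponents}
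\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $k\geq2$, let $\cE_{a,k}$ be the set of integers $n$ having divisors
$d_1<\cdots<d_k\leq d_1(1+(\log n)^{-a})$. By work of Ford, Green and
Koukoulopoulos and of Mao and Song, this set has density one for $a<\alpha_k$
and density zero for $a>\alpha_k$, where $\alpha_k=\beta_k/(1-\beta_k)$ is
determined by a subset-sum threshold. We describe this transition for every
fixed $k$. For $\alpha_k<a\leq3$, we find the exact power of $\log x$ in the
counting function of $\cE_{a,k}$. For $a$ in an interval just below
$\alpha_k$, we do the same for its complement. In the window
$a=\alpha_k+z/\sqrt{\log\log x}$, we prove a limit law. In particular,
$\cE_{\alpha_k,k}$ has a natural density strictly between $0$ and $1$.
When $k\leq4$, the law is Gaussian, this density is $1/2$, and the formula
above the threshold holds for all $a$. For $k=17$ and for all $k>256$, we show
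that the formula fails when $a$ is large.
\end{abstract}

\tableofcontents

\section{Introduction}

The question of how tightly the divisors of an integer can cluster goes back
to Erd\H{o}s; its history is described in \cite{HT,Ten13}. For a fixed number
of divisors, the scale attained by almost every integer was identified
recently. Here we count the integers whose divisors cluster more tightly or
less tightly than this, and we find the limiting distribution at the threshold
itself.

\subsection{Close divisors and their threshold}

For an integer $k\geq2$ and a real number $a$, let $\cE_{a,k}$ be the set of
integers $n\geq2$ having divisors
\[
d_1<\cdots<d_k\leq d_1\bigl(1+(\log n)^{-a}\bigr),
\]
and put $E_{a,k}(x)=\#(\cE_{a,k}\cap[1,x])$. Write $\alpha_k$ for the supremum
of the $a$ for which $E_{a,k}(x)\sim x$.

The theorems of Erd\H{o}s and Hall \cite{EH} and Maier and Tenenbaum \cite{MT}
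give $\alpha_2=\log3-1$. Raouj, Stef and Tenenbaum \cite{RST} showed that the
least logarithmic gap between divisors is
$3^{-\omega(n)}(\log n)(\log\log n)^{O(1)}$ for almost all $n$. With the
Erd\H{o}s--Kac theorem, this yields a Gaussian transition for $k=2$. Stef
\cite{Stef} bounded the number of $n\leq x$ without divisors $d<d'\leq2d$ by
$O(xe^{-c\sqrt{\log\log x}})$.

For general $k$, Ford, Green and Koukoulopoulos \cite{FGK} considered the
random set containing each $m\geq1$ independently with probability $1/m$. Let
$\beta_k$ be the supremum of the $c$ for which its part in $(D^c,D]$ has $k$
distinct subsets of equal sum with probability $1-o(1)$. They proved
$\alpha_k\geq\beta_k/(1-\beta_k)$ and conjectured equality. The conjecture was
established by Mao and Song \cite{MS} and by Hou and Zhao \cite{HZ}. More
precisely, \cite[Theorem~1.2]{MS} states that
\begin{equation}\label{eq:MS}
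\alpha_k=\frac{\beta_k}{1-\beta_k},\qquad E_{a,k}(x)=o(x)\quad(a>\alpha_k).
\end{equation}
This gives no rate on either side and leaves the case $a=\alpha_k$ open. Our
main result treats all three cases. The exponents $\theta_k^\pm$ in it are
defined in Subsection~\ref{sub:systems}.

\begin{theorem}\label{thm:main}
Fix $k\geq2$, and let $x\to\infty$.
\begin{enumerate}
\item Let $a>\alpha_k$ be fixed with $\theta_k^+(a)\leq2a$. This condition
holds whenever $a\leq3$ or $k\leq4$. Then
\begin{equation}\label{eq:above}
E_{a,k}(x)=x(\log x)^{-\theta_k^+(a)+o(1)}.
\end{equation}
\item There is a continuous decreasing bijection $F_k:\R\to(0,1)$ such that,
for every fixed $z\in\R$,
\[
\frac{E_{a,k}(x)}x\longrightarrow F_k(z)
\qquad\text{when}\quad a=\alpha_k+\frac z{\sqrt{\log\log x}}.
\]
In particular, $\cE_{\alpha_k,k}$ has natural density $F_k(0)\in(0,1)$. For
$k\leq4$, the function $F_k$ is the upper tail of a centred normal law, so this
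density is $1/2$.
\item There is $a_k\in(0,\alpha_k)$ such that, for every fixed
$a\in(a_k,\alpha_k)$,
\[
x-E_{a,k}(x)=x(\log x)^{-\theta_k^-(a)+o(1)}.
\]
\end{enumerate}
Moreover, $\theta_k^+(a)\asymp_k(a-\alpha_k)^2$ for $\alpha_k<a\leq3$, and
$\theta_k^-(a)\asymp_k(\alpha_k-a)^2$ for $0<a<\alpha_k$.
\end{theorem}

By monotonicity in $a$, the exceptional integers number
$O(x(\log x)^{-c})$, with $c=c(a,k)>0$, for every $a\neq\alpha_k$. The function
$F_k$ is given in \eqref{eq:F} in terms of Brownian motion. The standard
deviations for $k=2,3,4$ are $\log3$, about $0.60$, and about $0.40$.

Since $\alpha_k<0.1$, the range $a\leq3$ extends far past the threshold, and
one might expect \eqref{eq:above} for all $a$. This is false.

\begin{theorem}\label{thm:fail}
Let $k=17$ or $k>256$, and let $a>2^{k+1}$. Then there is $\eta>0$ such that
$E_{a,k}(x)\geq x(\log x)^{-\theta_k^+(a)+\eta}$ for all large $x$.
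\end{theorem}

We do not determine the exponent when $\theta_k^+(a)>2a$. Nor do we decide
whether the limit law is Gaussian for $k\geq5$, or whether (iii) holds for all
$0<a<\alpha_k$.

\subsection{Entropy systems and the two exponents}\label{sub:systems}

We extend the systems of \cite{FGK} by letting the density of prime factors
vary from layer to layer. Put $\Omega=\{0,1\}^k\subset\R^k$ and
$\one=(1,\ldots,1)$.

\begin{definition}[Flags and systems]
A \emph{flag} is a chain
$\cV:\langle\one\rangle\leq V_1\leq\cdots\leq V_r\leq\R^k$ of spaces spanned
by points of $\Omega$, where $V_r$ is \emph{non-degenerate}, that is, contained
in no hyperplane $x_s=x_t$ with $s\neq t$. A \emph{subflag} is a chain
$\cU:U_1\leq\cdots\leq U_r$ with $U_i\leq V_i$, each $U_i$ being spanned by
$\one$ and points of $\{-1,0,1\}^k$. It is \emph{proper} if $\cU\neq\cV$.

A \emph{system} $S$ consists of a flag, lengths $\ell_i\geq0$ with
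$\sum\ell_i=1$, and finite nonnegative measures $\nu_i$ on $V_i\cap\Omega$,
whose masses are denoted by $|\nu_i|$. Put $c_i=\ell_i+\cdots+\ell_r$ and
$c_{r+1}=0$. The $i$-th \emph{layer} is $(c_{i+1},c_i]$. The system is
\emph{balanced} if $|\nu_i|=\ell_i$ for all $i$.

A flag $\cW:\langle\one\rangle=W_0<\cdots<W_d$ is \emph{complete} if
$\dim W_j=j+1$. Let $\cW^R$ be the flag listing each of $W_0,\ldots,W_d$
exactly $R$ times. A system has \emph{order $R$} if its flag is some $\cW^R$
and layers with the same space have the same length.
\end{definition}

Let $Q(\lambda)=\lambda\log\lambda-\lambda+1$ and
$\Hh_\nu(U)=\sum_{C\in\R^k/U}\nu(C)\log(|\nu|/\nu(C))$. For $a\geq0$, define
\begin{gather*}
g_a(S,\cU)=\sum_{i=1}^r\bigl(\Hh_{\nu_i}(U_i)-\ell_i\dim(V_i/U_i)\bigr)
-a\dim(V_r/U_r),\\
G_a(S)=\min_{\cU}g_a(S,\cU)\leq0,\qquad
I(S)=\sum_{i=1}^r\ell_i\,Q(|\nu_i|/\ell_i).
\end{gather*}
A term of $I(S)$ with $\ell_i=0$ is $0$ if $\nu_i=0$ and $\infty$ otherwise.
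For balanced systems, $G_a(S)=0$ is the entropy condition of \cite{FGK} with
thresholds $(c_i+a)/(1+a)$.

\begin{definition}[Density exponents]
Put
\[
\theta_k^+(a)=\inf_S\bigl(I(S)-G_a(S)\bigr),\qquad\theta_1^+(a)=0.
\]
Call a step function $\lambda:[0,1]\to[0,\infty)$ \emph{$a$-feasible} if, for
every $R$, some system of order $R$ satisfies $G_a(S)=0$ and
$|\nu_i|=\int_{c_{i+1}}^{c_i}\lambda$ for all $i$. With
$I(\lambda)=\int_0^1Q(\lambda(u))\,du$, put
\[
\theta_k^-(a)=\inf\{I(\lambda):\lambda\text{ is not $a$-feasible}\}.
\]
\end{definition}

Here $I$ is the cost of an unusual distribution of prime factors, and $-G_a$ is
the cost of a coincidence among their logarithms. By Lemma~\ref{lem:basic}, the
first infimum may be restricted to systems of order $1$, so it is the least
value of finitely many finite-dimensional convex programs.

The extraction of flags and the use of subflags in first and second moments
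come from \cite{FGK}. Joint concavity in lengths and measures, and the
three-point measure in Lemma~\ref{lem:mult}, are used in \cite{MS,HZ}. Hitting
a dense set with two further primes is an idea of \cite{MT}. The main additions
here are the duality argument of Section~\ref{sec:entropy} and
Proposition~\ref{prop:likely}, which needs no strict entropy inequality and
has an exponentially small failure probability. Our proofs do not rely on the
results of \cite{FGK,HZ,MS}.

Section~\ref{sec:entropy} studies the optimization problem, and
Section~\ref{sec:poisson} constructs close subset sums in a Poisson model.
Section~\ref{sec:arith} links the model to integers and proves a first-moment
bound. The three ranges of $a$ occupy
Sections~\ref{sec:above}--\ref{sec:below}, and Section~\ref{sec:proof}
assembles Theorem~\ref{thm:main}. The cases $k\leq4$ are computed in
Appendix~\ref{app}. Unless otherwise stated, positive constants $c,C$ and
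implied constants depend only on $k$.

\section{Entropy preliminaries and multipliers}\label{sec:entropy}

\subsection{Operations on systems}

If $I(S)<\infty$ and $u$ lies in the $i$-th layer, write $V(u)=V_i$ and
$\nu(u)=\nu_i/\ell_i$.

\begin{lemma}\label{lem:basic}
Let $a\geq0$.
\begin{enumerate}
\item For a fixed flag and subflag, $g_a(S,\cU)$ is continuous and jointly
concave in $a$, the lengths and the measures.
\item Merging consecutive layers with the same space does not decrease $G_a$,
increase $I$, or destroy balance. Every system can be replaced by one of order
$1$ with these three provisos.
\item If $G_a(S)=0$ and $\lambda\geq1$, then multiplying all $\nu_i$ by
$\lambda$ gives a system with $G_{\lambda a}=0$.
\item Suppose that $I(S)<\infty$. Let $U(u)\leq V(u)$, for $0<u\leq1$, be spaces
spanned by $\one$ and points of $\{-1,0,1\}^k$, which grow as $u$ decreases.
Then
\[
\int_0^1\bigl(\Hh_{\nu(u)}(U(u))-\dim(V(u)/U(u))\bigr)\,du
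-a\dim(V_r/U(0+))\geq G_a(S).
\]
In particular, subdividing layers, with the measures divided in proportion,
preserves $G_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
The quantity $\Hh_\nu(U)$ is $|\nu|$ times a Shannon entropy. It is therefore
continuous, homogeneous and concave in $\nu$, and hence superadditive. With the
convexity of $Q$, this gives (i) and the first part of (ii). To reach order
$1$, merge all repetitions and complete the flag by inserting layers of length
and mass zero. The insertions change neither $G_a$ nor $I$. In (iii), each new
gap is at least $\lambda$ times the old one.

For (iv), choose $u_i$ uniformly in each nonempty layer and put $U_i=U(u_i)$.
In an empty layer put $U_i=U_{i-1}$, where $U_0=\langle\one\rangle$. This is a
subflag with $U_r\leq U(0+)$. Now average the inequality
$g_a(S,\cU)\geq G_a(S)$.
\end{proof}

Define
\[
\alpha=\max\{a\geq0:G_a(S)=0\text{ for some balanced system }S\}.
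\]
The value $a=0$ is admissible, by giving all the length to $\langle\one\rangle$.
The constant subflag $\langle\one\rangle$ forces $a\leq k$. The maximum exists
because the balanced systems of order $1$ form a compact set. We call $S$
\emph{critical} if it is balanced and $G_\alpha(S)=0$. By
Lemma~\ref{lem:basic}, there are critical systems of every order. We shall see
in Section~\ref{sec:proof} that $\alpha=\alpha_k$.

\subsection{Multipliers}

Fix a flag $\cV=\cW^R$. For nonnegative weights $\pi$ on its proper subflags,
with total $|\pi|$, put
\[
h_i(\pi)=\max_\mu\sum_\cU\pi(\cU)\Hh_\mu(U_i),\qquad
w_i(\pi)=\sum_\cU\pi(\cU)\dim(V_i/U_i),
\]
where $\mu$ runs over probability measures on $V_i\cap\Omega$. For systems on
$\cV$, with arbitrary lengths,
\begin{equation}\label{eq:lagrange}
\sum_\cU\pi(\cU)g_a(S,\cU)\leq\sum_i\bigl(|\nu_i|h_i-\ell_iw_i\bigr)-aw_r,
\end{equation}
and equality is attainable for any given lengths and masses. We call $\pi$ a
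\emph{multiplier} if $w_r=1$ and $h_i\leq w_i+\alpha$ for all $i$. For a
multiplier, \eqref{eq:lagrange} gives
\begin{equation}\label{eq:dual}
a-\alpha\leq\sum_ih_i(\pi)\bigl(|\nu_i|-\ell_i\bigr)-|\pi|G_a(S).
\end{equation}

\begin{lemma}\label{lem:mult}
If $h_i\leq w_i+\alpha w_r$ for all $i$, then $|\pi|\leq C\alpha w_r$, with $C$
independent of $R$. The multipliers of $\cW^R$ form a nonempty compact set, and
$\alpha>0$.
\end{lemma}

\begin{proof}
For a proper subflag, let $i$ be least with $U_i\neq V_i$. Then $i$ is the first
index with $V_i=W_j$ for some $j\geq1$, and $U_i=W_{j-1}$. Let $\pi_j$ be the
weight of the subflags with this value of $j$. Choose
$\omega\in(W_j\cap\Omega)\setminus W_{j-1}$. The points $0,\omega,\one-\omega$
are distinct modulo $W_{j-1}$. Testing $h_i$ with the uniform measure on them,
we obtain
\[
\alpha w_r\geq h_i-w_i\geq(\log3-1)\pi_j-k(\pi_1+\cdots+\pi_{j-1}).
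\]
The first assertion follows by induction on $j$.

For $a>\alpha$, the concave functions $g_a(\cdot,\cU)$, with $\cU$ proper, are
never all nonnegative on the compact convex set of balanced systems on $\cV$.
By the minimax theorem, some $\pi$ with $|\pi|=1$ makes the left side of
\eqref{eq:lagrange} negative on this set. Taking $\ell_i=1$ gives
$h_i<w_i+aw_r$. A limit point as $a\downarrow\alpha$ satisfies
$h_i\leq w_i+\alpha w_r$, so $1\leq C\alpha w_r$. Thus $\alpha>0$, and $\pi/w_r$
is a multiplier. The multipliers form a closed set, which is bounded by the
first assertion.
\end{proof}

\subsection{The limiting functional}

For continuous $f:[0,1]\to\R$ with $f(0)=0$, define
\[
Z_R(f)=\max_S\min_\pi\sum_ih_i(\pi)\bigl(f(c_i)-f(c_{i+1})\bigr),
\]
where $S$ runs over the critical systems of order $R$ and $\pi$ over the
multipliers of the flag of $S$. Write $\|\cdot\|$ for the supremum norm, put
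$\iota(u)=u$, and let $\mathbf B$ be standard Brownian motion on $[0,1]$.

\begin{lemma}\label{lem:Z}
The sequence $Z_{2^j}(f)$ decreases to a finite limit $Z(f)$, and
\begin{equation}\label{eq:F}
F_k(z)=\Pp\bigl(Z(\mathbf B)\geq z\bigr)
\end{equation}
is a continuous decreasing bijection from $\R$ to $(0,1)$.
\end{lemma}

\begin{proof}
Merging layers in pairs turns a critical system of order $2R$ into one of order
$R$. Repeating each space twice turns a multiplier of $\cW^R$ into one of
$\cW^{2R}$. Hence $Z_{2R}\leq Z_R$.

For a multiplier, $0\leq h_i\leq k|\pi|\ll1$, and $h_{i+1}\leq h_i$ whenever
$V_{i+1}=V_i$. So $(h_i)$ has variation $O(1)$, and partial summation gives
$|Z_R(f)-Z_R(f')|\leq C\|f-f'\|$. Also $Z_R(0)=0$. For a critical system,
\eqref{eq:lagrange} gives $\sum\ell_ih_i\geq\alpha$, whence
$Z_R(f+s\iota)\geq Z_R(f)+\alpha s$ for $s\geq0$. These properties pass to $Z$.

The bridge $\mathbf B-\mathbf B(1)\iota$ is independent of $\mathbf B(1)$. Given
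the bridge, $Z(\mathbf B)$ is thus the image of a normal variable under a
homeomorphism of $\R$. Its law therefore has no atoms and has full support.
\end{proof}

The next lemma realizes the first-order gain predicted by $Z_R$.

\begin{lemma}\label{lem:perturb}
Let $z<Z_R(f)$, let $S^*$ attain the maximum in $Z_R(f)$, and put
$\phi_i=f(c_i^*)-f(c_{i+1}^*)$. For all small $\eps>0$, there is a system
$S_\eps$ on the flag of $S^*$ such that
\[
|\nu_i|=\ell_i+\eps\phi_i,\qquad G_{\alpha+\eps z}(S_\eps)=0,\qquad
I(S_\eps)<\infty,
\]
and $S_\eps\to S^*$ as $\eps\to0$.
\end{lemma}

\begin{proof}
Suppose first that the first two conditions are incompatible for every small
$\eps$. The minimax theorem then gives $\pi_\eps$ with $|\pi_\eps|=1$ and
\begin{equation}\label{eq:separate}
\Bigl(\sum_i\ell_i(h_i-w_i)-\alpha w_r\Bigr)
+\eps\Bigl(\sum_i\phi_ih_i-zw_r\Bigr)<0
\end{equation}
for all lengths with $\ell_i+\eps\phi_i\geq0$. Let $\pi$ be a limit point of
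$\pi_\eps$ as $\eps\to0$. Any fixed positive lengths are eventually allowed, so
$\pi$ satisfies $h_i\leq w_i+\alpha w_r$ for all $i$. By Lemma~\ref{lem:mult},
$w_r>0$ and $\pi/w_r$ is a multiplier.

The lengths $\ell_i^*$ are also allowed, since $\phi_i=0$ when $\ell_i^*=0$.
For them the first bracket in \eqref{eq:separate} is nonnegative, by
\eqref{eq:lagrange}. So the second is negative, and in the limit
$\sum\phi_ih_i(\pi/w_r)\leq z$. This contradicts $z<Z_R(f)$.

Hence some system $S$ satisfies the first two conditions for some small
$\eps_0$. For $\eps<\eps_0$, put
$S_\eps=(1-\eps/\eps_0)S^*+(\eps/\eps_0)S$ and apply
Lemma~\ref{lem:basic}(i). An empty layer of $S_\eps$ has $\ell_i^*=0$, and so
has mass zero. Thus $I(S_\eps)<\infty$.
\end{proof}

\subsection{Bounds for the upper exponent}

By its definition, $\theta_k^+$ is nondecreasing and Lipschitz in $a$.

\begin{lemma}\label{lem:theta}
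Let $a>0$.
\begin{enumerate}
\item If $\alpha<a\leq3$, then $\theta_k^+(a)\asymp(a-\alpha)^2$.
\item We have $\theta_k^+(a)\leq a+\theta^+_{\lceil k/2\rceil}(a)$.
\item If $k\leq4$ or $a\leq3$, then $\theta_k^+(a)\leq2a$.
\item If $2^{d-1}<k\leq2^d$, then $\theta_k^+(a)\geq ad-2^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Lemma~\ref{lem:basic}(iii), applied to a critical system, gives
$\theta_k^+(a)\leq Q(a/\alpha)\leq(a/\alpha-1)^2$. Conversely,
$|\lambda-1|\ll Q(\lambda)^{1/2}+Q(\lambda)$. So \eqref{eq:dual} and
Cauchy--Schwarz give $a-\alpha\ll I(S)^{1/2}+I(S)-G_a(S)$ for every system of
order $1$.

(ii) Embed a system in $\R^{\lceil k/2\rceil}$ into $\R^k$ by duplicating
$\lfloor k/2\rfloor$ coordinates. Append an empty layer whose space is spanned
by $V_r$ and the indicator of the new coordinates. This space is
non-degenerate, $I$ is unchanged, and $G_a$ drops by at most $a$.

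(iii) For $k\leq4$, use (ii). For $a\leq3$, take $V_1=\langle\one\rangle$,
$V_2=\R^k$, $\ell_2=a/3$ and $|\nu_1|=\ell_1$, and let $\nu_2$ be uniform of
mass $4\ell_2/\log2$. A coset of $U$ contains at most $2^{\dim U}$ points of
$\Omega$, so $\Hh_{\nu_2}(U)\geq(\ell_2+a)\dim(\R^k/U)$. Hence $G_a=0$, while
$I=\frac a3Q(4/\log2)<2a$.

(iv) A basis of $V_r/\langle\one\rangle$ consisting of cube points separates
the $k$ coordinates, so it has at least $d$ elements. The constant subflag then
gives $-G_a(S)\geq ad-k\log2\sum|\nu_i|$. Finally,
$Q(\lambda)-\lambda k\log2\geq1-2^k$.
\end{proof}

\section{Close subset sums of a Poisson process}\label{sec:poisson}

Let $\Pi$ be a Poisson process of intensity one on $\R$. Let $\cC(T,A)$ be the
event that $\Pi\cap(0,T]$ has $k$ distinct subsets whose sums $\sum e^t$ lie in
an interval of length $e^{-A}$.

\subsection{Signed sums in a prescribed set}

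A \emph{signed sum from $J$} is a sum $\sum_{t\in\Pi\cap J}\epsilon_te^t$ with
$\epsilon_t\in\{-1,0,1\}$ not all zero. With probability $8e^{-4}$, the interval
$(s,s+4]$ contains exactly two points. Given this, and naming them $t,t'$ in
random order,
\begin{equation}\label{eq:two}
e^t-e^{t'}\text{ has density }\gg e^{-s}\text{ on }[-11e^s,11e^s].
\end{equation}
The following lemma shows that a longer interval reaches much sparser sets.

\begin{lemma}\label{lem:hit}
Let $B\subseteq[-e^s,e^s]$ have measure $|B|>0$. The probability that no signed
sum from $(s,s+m]$ lies in $B$ is $O(e^{s-cm}/|B|)$, with absolute constants.
\end{lemma}

\begin{proof}
By scaling, assume $s=0$. Put $\eta=1/10$ and $B_0=B$. If $(i\eta,(i+1)\eta]$
meets $\Pi$, let $t$ be its first point and put $B_{i+1}=B_i+\{0,\pm e^t\}$.
Otherwise put $B_{i+1}=B_i$. Since $11\leq10e^\eta$, induction gives
$B_i\subseteq[-11e^{i\eta},11e^{i\eta}]$. Thus $q_i=e^{-i\eta}|B_i|\leq22$.

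Condition on $\Pi\cap(0,i\eta]$. When $t$ exists,
\[
0\leq3|B_i|-|B_{i+1}|\leq2|B_i\cap(B_i+e^t)|+|B_i\cap(B_i+2e^t)|.
\]
The variable $e^t$ has density $O(e^{-i\eta})$, and
$\int|B_i\cap(B_i+v)|\,dv=|B_i|^2$. So the right side has mean $O(q_i|B_i|)$.
Since $|B_{i+1}|\geq|B_i|$, for $0<\sigma<1$ we obtain
\[
\E\,q_{i+1}^{-\sigma}\leq q_i^{-\sigma}e^{\sigma\eta}
\bigl(e^{-\eta}+(1-e^{-\eta})3^{-\sigma}+O(q_i)\bigr).
\]
As $(1-e^{-\eta})\log3>\eta$, we may fix a small $\sigma$ for which this is at
most $\lambda q_i^{-\sigma}+O(1)$, with $0<\lambda<1$.

Put $X_j=q_{40j}^{-\sigma}\geq1/22$, and let $\mathcal F_j$ be the event that no
signed sum from $(0,4j]$ lies in $B$. If two points of $(4j,4j+4]$ satisfy
$e^t-e^{t'}\in B_{40j}$, then $\mathcal F_{j+1}$ fails. By \eqref{eq:two}, for
every $A>0$,
\[
\E\bigl(1_{\mathcal F_{j+1}}(X_{j+1}+A)\bigm|\Pi\cap(0,4j]\bigr)
\leq1_{\mathcal F_j}\bigl(\lambda X_j+C+A-cAX_j^{-1/\sigma}\bigr).
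\]
Put $X^*=2C/(1-\lambda)$, and fix $A$ with $cA(X^*)^{-1/\sigma}\geq C$. Whether
$X_j\geq X^*$ or not, the last bracket is at most
$\frac{1+\lambda}2X_j+A\leq(1-c')(X_j+A)$, with $c'>0$ absolute. Therefore
$\Pp(\mathcal F_j)\ll(1-c')^j(X_0+A)\ll(1-c')^j/|B|$.
\end{proof}

\subsection{Random labels and collisions}

Fix $M\geq1$. In the rest of this section, $T$ is an integer that is large in
terms of $k$ and $M$. We first construct labels whose frequencies are accurate
on every interval.

\begin{lemma}\label{lem:labels}
Let $N\leq(M+1)T$, and let $\mu_1,\ldots,\mu_N$ be probability measures on
$\Omega$ forming at most $M$ constant runs. There is a random sequence
$(\omega_i)$, with $\mu_i(\omega_i)>0$, such that two independent copies satisfy
\[
\Pp(\omega_i-\omega_i'\in U_i\text{ for all }i)
\leq\exp\Bigl(-\sum_i\Hh_{\mu_i}(U_i)+T^{2/5}\Bigr)
\]
for every chain $\langle\one\rangle\leq U_1\leq\cdots\leq U_N$.
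\end{lemma}

\begin{proof}
Cut the runs into $O_M(T^{1/3})$ blocks of length at most $T^{2/3}$, and start
with independent $\omega_i$ of law $\mu_i$. In a block of length $m$ and law
$\mu$, a most likely vector of counts $(m_\omega)$ has probability at least
$T^{-2^k}$. Maximality gives
$m_{\omega'}\mu(\omega)\leq(m_\omega+1)\mu(\omega')$, and summing over $\omega'$
gives $m_\omega\geq m\mu(\omega)-1$.

We condition on the following event. Every block has these counts, and in every
subinterval of a block each count is at least its mean minus $T^{1/3}\log T$.
By Hoeffding's inequality, the second requirement fails in a given block with
probability $O(T^2e^{-2\log^2T})$. So the event has probability at least
$\exp(-O_M(T^{1/3}\log T))$.

Given $\omega'$, the required probability is therefore at most
$\exp(O_M(T^{1/3}\log T))\prod_i\mu_i(\omega_i'+U_i)$. The chain changes fewer
than $k$ times. Cutting there leaves whole blocks and at most $2k$ parts of
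blocks. On each of them, apply the lower bounds on the counts to the labels
with $\mu(\omega)\geq1/T$. Any other label contributes at most $\log T$ to the
entropy sum over that piece. Hence
\[
-\sum_i\log\mu_i(\omega_i'+U_i)\geq\sum_i\Hh_{\mu_i}(U_i)-O_M(T^{1/3}\log^2T).
\qedhere
\]
\end{proof}

Let $S$ be a system with $I(S)<\infty$, at most $M$ layers, and total mass at
most $M$. Let $a\geq0$ and $\delta=e^{-aT}$. Choose a complete flag
$W_0<\cdots<W_d=V_r$ containing every $V_i$, and points
$\omega^j\in(W_j\cap\Omega)\setminus W_{j-1}$. Put
\[
T_j=T\max\{c_i:V_i\geq W_j\},\qquad K_j=T^2e^{T_j}/\delta\qquad(1\leq j\leq d).
\]
The \emph{level} of a point $t$ is $\lceil t\rceil$. For a finite set
$P\subset(0,T]$ and an interval $J\subseteq(0,1]$, put
\[
D(J)=\#\{t\in P:\lceil t\rceil/T\in J\}-T\int_J|\nu(u)|\,du.
\]
We say that $P$ \emph{$\Delta$-fits $S$ below $Tc_i$} if $|D(J)|\leq\Delta$ for
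all intervals $J\subseteq(0,c_i]$, and the sum of $|D(J)|$ over the layers in
$(0,c_i]$ is at most $\Delta$. When $c_i=1$, we simply say that $P$
$\Delta$-fits $S$.

Suppose that $\#P\leq(M+1)T$, that the levels are given, and that the points
$t_1,t_2,\ldots$ are independent and uniform in their unit intervals, listed
with nonincreasing levels. Let $\mu_i$ be the normalization of
$\nu(\lceil t_i\rceil/T)$, or the point mass at $0$ if that measure vanishes.
Take labels from Lemma~\ref{lem:labels}, independently of the points, and write
\[
\sum_i\omega_ie^{t_i}\equiv\sum_{j=1}^dY_j\omega^j\pmod{\langle\one\rangle}.
\]
Only points below $T_j$ contribute to $Y_j$, so $|Y_j|\leq T^2e^{T_j}-1$. Let
$\rho_j$ be the law of
$(\lfloor Y_j/\delta\rfloor,\ldots,\lfloor Y_d/\delta\rfloor)$ given $P$.

\begin{lemma}\label{lem:collision}
If $\Delta\geq T^{2/5}$ and $P$ $\Delta$-fits $S$ below $T_j$, then
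\[
\E\sum_y\rho_j(y)^2\leq\exp\bigl(-TG_a(S)+C\Delta\bigr)\prod_{l\geq j}K_l^{-1},
\]
where $C$ is independent of $M$.
\end{lemma}

\begin{proof}
The left side is the probability that two independent labellings give the same
vector. Fix the labellings, and let $\widetilde U_i$ be spanned by $W_{j-1}$ and
the $\omega_l-\omega_l'$ with $l\leq i$. Call $i$ a pivot if
$\widetilde U_i\neq\widetilde U_{i-1}$. A collision implies
$\sum(\omega_i-\omega_i')e^{t_i}=O(\delta)$ modulo $W_{j-1}$. The differences at
the pivots are linearly independent modulo $W_{j-1}$. Given the other points,
each pivot therefore has $e^{t_i}$ in an interval of length $O(\delta)$. So a
collision has probability $\ll\prod_{\text{pivots}}\delta e^{-\lceil t_i\rceil}$.

For $uT\leq T_j$, let $U(u)=\widetilde U_i$, where $i$ is the number of points
of level at least $uT$. For $uT>T_j$, let $U(u)=V(u)$; this space lies in
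$W_{j-1}$, and there are no pivots at these levels. Counting dimensions gives
\[
\prod_{\text{pivots}}\delta e^{-\lceil t_i\rceil}
\leq\exp\Bigl(T\int_0^1\dim(V(u)/U(u))\,du+aT\dim(V_r/U(0+))\Bigr)
\prod_{l\geq j}\delta e^{-T_l}.
\]
Next, $(0,T_j/T]$ splits into whole layers and at most $2k$ other intervals on
which both $U(u)$ and $\nu(u)$ are constant. Entropy decreases as the space
grows, and is at most $k$ for a probability measure on $\Omega$. The fit
therefore gives
\[
\sum_i\Hh_{\mu_i}(\widetilde U_i)\geq T\int_0^1\Hh_{\nu(u)}(U(u))\,du
-k(2k+1)\Delta.
\]
There are $T^{O(1)}$ possible chains $(\widetilde U_i)$. Bound the probability
of each by Lemma~\ref{lem:labels}, and apply Lemma~\ref{lem:basic}(iv).
\end{proof}

\subsection{Construction of close sums}

We shall take $P$ to be the part of $\Pi\cap(0,T]$ outside disjoint intervals
$J_1,\ldots,J_d$ with integer endpoints. Suppose that, for some $y\in\Z^d$,
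\begin{equation}\label{eq:complete}
\rho_1(y)>0,\quad\text{and a signed sum from $J_j$ lies in }
[\delta y_j,\delta y_j+\delta)\text{ for each }j.
\end{equation}
Label $P$ so as to produce $y$. In $J_j$, give the labels
$\one-\omega^j,\omega^j,0$ to the points with $\epsilon_t=1,-1,0$, respectively.
The total labelled sum is $O(\delta)$ modulo $\langle\one\rangle$. The $k$
coordinates of the labels thus define subsets whose sums differ by $O(\delta)$.
These subsets are distinct, because $\one$ and the labels span the
non-degenerate space $V_r$.

\begin{proposition}\label{prop:rare}
For fixed $a\geq0$, we have
$\Pp(\cC(T+3\log T,aT-C))\geq e^{-T\theta_k^+(a)-o(T)}$.
\end{proposition}

\begin{proof}
Fix $S$ with $I(S)<\infty$, and fix $0<\eps<1$. Take $J_j=(s_j,s_j+4]$ with
$s_j=\lceil T_j+2\log T\rceil+4(d-j)$. By Stirling's formula, with probability
$e^{-TI(S)-o(T)}$ the set $P$ has exactly $\lfloor T|\nu_i|\rfloor$ points in
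the $i$-th layer for every $i$. Given this, it $\eps T$-fits $S$ with
probability $1-o(1)$.

Let $B$ be the union of the cubes $\delta(y+[0,1)^d)$ with $\rho_1(y)>0$. Then
$B\subseteq\prod[-e^{s_j},e^{s_j}]$. Given the fit, Lemma~\ref{lem:collision}
and Markov's inequality show that, with probability at least $1/2$,
\[
|B|\geq\delta^d\Bigl(\sum_y\rho_1(y)^2\Bigr)^{-1}
\geq e^{TG_a(S)-O(\eps T)}\prod_je^{s_j}.
\]
Applying \eqref{eq:two} independently in each $J_j$, we see that
\eqref{eq:complete} holds with conditional probability $\gg|B|\prod e^{-s_j}$.
Since $S$ and $\eps$ are arbitrary, the result follows.
\end{proof}

When $G_a(S)=0$, longer intervals $J_j$ make the construction succeed with high
probability.

\begin{proposition}\label{prop:likely}
There is $C_0=C_0(k)\geq1$ with the following property. Let $G_a(S)=0$ and
$T^{2/5}\leq\Delta\leq T$. There is a union $J$ of at most $k$ intervals, of
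total length at most $C_0\Delta$, such that
\[
\Pp\bigl(\mathcal A,\ \Pi\cap(0,T]\text{ $\Delta$-fits }S,\
\cC(T+C_0\Delta,aT-C_0)\text{ fails}\bigr)\leq C_0e^{-\Delta}\Pp(\mathcal A)
\]
for every event $\mathcal A$ determined by the levels of $\Pi\setminus J$.
\end{proposition}

\begin{proof}
Let $K\geq3$ be an integer to be chosen, and put
\[
m_{d+1}=\lceil\Delta\rceil,\quad m_j=Km_{j+1},\quad
s_j=\lceil T_j\rceil+2m_{j+1},\quad J_j=(s_j,s_j+m_j].
\]
These intervals are disjoint, since $s_{j+1}+m_{j+1}\leq s_j$. Let $J$ be their
union. Independently of $\mathcal A$, each $J_j$ has at most $2m_j$ points,
except with probability $O(e^{-\Delta})$. Only the intervals $J_l$ with $l>j$
meet $(0,T_j]$. Outside this exceptional event, the fit of $\Pi\cap(0,T]$
therefore implies that $\#P\leq(M+1)T$ and that $P$ $5m_{j+1}$-fits $S$ below
$T_j$ for every $j$.

We now condition only on the levels of $\Pi\setminus J$, assuming that they
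have these last properties. By Lemma~\ref{lem:collision} and Markov's
inequality, except with probability $O(e^{-\Delta})$,
\[
\sum_y\rho_j(y)^2\leq\Lambda_j\prod_{l\geq j}K_l^{-1},\qquad
\Lambda_j=e^{Cm_{j+1}}\qquad(1\leq j\leq d),
\]
where $C$ does not depend on $K$. Fix such a $P$.

\begin{claim}
The support of $\rho_1$ contains a nonempty set $\mathcal G$ in which every
occurring tail $(y_{j+1},\ldots,y_d)$, including the empty tail when $j=d$, is
preceded by at least $cK_j/\Lambda_j$ values of $y_j$.
\end{claim}

\begin{proof}
First delete every $y$ with
$\rho_j(y_j,\ldots,y_d)>2d\Lambda_j\prod_{l\geq j}K_l^{-1}$ for some $j$. This
removes mass at most $1/2$. Then, as long as some tail violates the claim,
delete all remaining vectors with that tail. Such a step removes mass at most
$2dc\prod_{l>j}K_l^{-1}$. For each $j$ there are at most $3^d\prod_{l>j}K_l$
tails, and each is deleted at most once. The further loss is at most
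$2d^23^dc$, which is less than $1/2$ for small $c$.
\end{proof}

Expose $\Pi$ in $J_d,\ldots,J_1$ in turn. Suppose that $y_{j+1},\ldots,y_d$ have
been chosen. Let $B$ be the union of the intervals
$[\delta y_j,\delta y_j+\delta)$ over the values supplied by the claim. Then
$B\subseteq[-e^{s_j},e^{s_j}]$ and $|B|\geq e^{s_j-(C+3)m_{j+1}}$. If $K$ is
large in terms of $k$, Lemma~\ref{lem:hit} gives a signed sum from $J_j$ in $B$,
except with probability $O(e^{-\Delta})$. This sum determines $y_j$. After $d$
steps we have \eqref{eq:complete}, using only points below $T+O(\Delta)$.
\end{proof}

\section{Arithmetic setup and the first-moment bound}\label{sec:arith}

From now on, $a>0$ is bounded and $x$ is large. Implied constants in counts of
integers may depend on the bound for $a$ and on $R$. Put
\[
L=\lceil\log\log x\rceil,\quad y=\exp(L^3),\quad L_0=\lceil4\log L\rceil,\quad
L'=L-2L_0.
\]
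A quantity is \emph{negligible} if it is $O_A(e^{-AL})$ for every $A$. Let
$b(n)$ be the largest divisor of $n$ composed of primes at most $y$, and call
$n/b(n)$ the \emph{large part} of $n$. Define
\[
N_n(u)=\frac1L\#\{p\mid n:p>y,\ \log\log p\leq uL\}\qquad(0\leq u\leq1).
\]
We use Mertens' estimates, the prime number theorem and the Brun--Titchmarsh
inequality in their usual forms \cite{MV}.

\subsection{Transfer from the Poisson process}

The Kubilius model, in the form proved in \cite{Ten99}, states the following.
For $\mathbf n$ uniform on the integers in $[1,x]$, the exponents in $\mathbf n$
of the primes $p\leq x^{1/v}$ are within $O(v^{-v}+x^{-1/2})$, in total
variation, of independent variables with laws $(1-1/p)p^{-j}$, $j\geq0$.

\begin{lemma}\label{lem:couple}
One can couple $\mathbf n$ with $\Pi$ and with a $y$-smooth random integer
$\mathbf b$, independent of $\Pi$ and satisfying $\Pp(\mathbf b=b)\leq1/b$, so
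that the following hold outside an event of negligible probability.
\begin{enumerate}
\item $b(\mathbf n)=\mathbf b$.
\item If $\cC(L',aL+2L_0)$ occurs, then $\mathbf n\in\cE_{a,k}$.
\item For $0\leq u\leq1$,
\[
\#(\Pi\cap(0,uL-2L_0])\leq LN_{\mathbf n}(u)\leq\#(\Pi\cap(0,uL])+\Xi,
\]
where $\Xi\leq L/\sqrt{\log L}$, and the variable $\Xi\geq0$ has mean
$O(\log L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give the primes consecutive intervals $J_p\subset\R$ of lengths $-\log(1-1/p)$.
By the prime number theorem, a common translation arranges that
$t+L_0=\log\log p+O(e^{-c\sqrt{\log p}})$ for $t\in J_p$. The events
$\Pi\cap J_p\neq\varnothing$ are independent and have probability $1/p$. We use
them as the events of divisibility by $p>y$ in the independent model, and let
$\mathbf b$ be the contribution of the primes $p\leq y$.

Let $\mathcal P$ be the set of primes whose intervals meet $(0,L']$. They
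satisfy $L^4\ll\log p\ll L^{-4}\log x$. So the model can be coupled to
$\mathbf n$, up to $\max\mathcal P$, with negligible error. The probability that
some $J_p$ with $p\in\mathcal P$ contains two points is $O(1/y)$. Otherwise the
points $t\in\Pi\cap(0,L']$ give distinct prime factors $p$ of $\mathbf n$ with
$\log p=e^{t+L_0}+O(e^{-L^{3/2}})$.

In (ii), we thus obtain $k$ divisors whose logarithms differ by at most
$2e^{-aL-L_0}\leq\frac12(\log x)^{-a}$, which suffices. In (iii), let $\Xi$ be
$2$ plus the number of prime factors of $\mathbf n$ outside $\mathcal P$. The
primes up to $x$ outside $\mathcal P$ have reciprocal sum $O(\log L)$. This
bounds the mean, and shows that $m$ of them divide $\mathbf n$ with probability
at most $(C\log L)^m/m!$.
\end{proof}

\subsection{Repeated large parts}

Call $n\in(\sqrt x,x]$ \emph{regular} if $b(n)\leq\exp(L^5)$ and its large part
is squarefree with at most $L^2$ prime factors. The other integers up to $x$
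form a negligible proportion. Indeed, $\sum_{p>y}p^{-2}\ll1/y$ and
$\sum_{n\leq x}\tau(n)\ll xe^L$, while the reciprocal sum of the $y$-smooth
integers exceeding $\exp(L^5)$ is at most
\[
e^{-L^2}\prod_{p\leq y}\bigl(1-p^{-1+1/\log y}\bigr)^{-1}\ll e^{-L^2}L^{O(1)}.
\]
Put $\delta=(2e)^ae^{-aL}$. Distinct integers are called \emph{close} if their
logarithms lie in an interval of length $\delta$. Every regular $n\in\cE_{a,k}$
has $k$ close divisors. If $m$ of them have the same large part, then $b(n)$
lies in the set $\mathcal B_m$ of integers $b\leq\exp(L^5)$ with $m$ close
divisors. The case $m=2$ of the next lemma is as in \cite{HZ,MS}.

\begin{lemma}\label{lem:small}
For $m=2,3$, we have $\sum_{b\in\mathcal B_m}1/b\ll\delta^{m-1}L^{O(1)}$.
\end{lemma}

\begin{proof}
All integer variables below are at most $\exp(L^5)$, so an unrestricted
reciprocal sum is $O(L^5)$. Each $b\in\mathcal B_2$ is divisible by some $uv$
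with $u<v\leq ue^\delta$, and the sum of $1/v$ over this range is at most
$\delta$.

For $m=3$, define the height of a reduced fraction $u/v>0$ to be $uv$. Clearing
denominators shows that distinct fractions of heights $h,h'$ have logarithms at
least $1/(2\sqrt{hh'})$ apart. Given close divisors $d_1,d_2,d_3$ of $b$, let the
exponent of each prime in $g$ be the median of its exponents in the $d_s$. The
heights $h_s$ of $d_s/g$ satisfy
\[
h_1h_2h_3=\operatorname{lcm}(d_1,d_2,d_3)/\gcd(d_1,d_2,d_3),
\]
which divides $b$. By the spacing bound, two of the heights, say $h_1$ and
$h_2$, are at least $1/(2\delta)$. Fix $d_3/g$. For $H\geq1/(2\delta)$, the
same bound leaves $O(\delta H)$ choices of $d_1/g$ with height in $[H,2H)$.
Hence the sum of $1/h_1$ is $O(\delta L^5)$, and likewise for $h_2$. It remains
to sum freely over $d_3/g$ and $b/(h_1h_2h_3)$.
\end{proof}

\subsection{Distinct large parts}

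We now count integers directly. The use of an additional prime to account for
the size of $n$ is adapted from \cite[Section~6]{MS}.

\begin{proposition}\label{prop:first}
Fix $R\geq1$. To each regular $n$ having $k$ close divisors with distinct large
parts, one can assign a system $S(n)$ of order $R$, from a family of
$L^{O(1)}$ systems, such that
\begin{equation}\label{eq:masses}
|\nu_i|=N_n(c_i)-N_n(c_{i+1})+O(1/L)
\end{equation}
and, for all $S$ and $b$,
\[
\#\{n:S(n)=S,\ b(n)=b\}\ll xL^{O(1)}\frac{\tau(b)^k}b\,e^{-L(I(S)-G_a(S))}.
\]
\end{proposition}

\begin{proof}
Choose such divisors $d_1,\ldots,d_k$. Label each prime $p>y$ dividing $n$ by
$\omega(p)=(1_{p\mid d_s})_{s\leq k}$. Then
\begin{equation}\label{eq:relation}
\sum_p\omega(p)\log p\equiv-(\log b(d_s))_{s\leq k}+O(\delta)
\pmod{\langle\one\rangle}.
\end{equation}
Scan these primes in decreasing order, and select $p$ whenever $\omega(p)$ is
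outside the span of $\one$ and the earlier labels. The selected primes
$p_1>\cdots>p_d$ give a complete flag, with $W_j$ spanned by
$\one,\omega(p_1),\ldots,\omega(p_j)$. The space $W_d$ is non-degenerate because
the large parts are distinct.

Choose a linear form $\psi$, depending only on these labels, with
$\psi(\one)=0$ and $\psi(\omega(p_j))=1$ for all $j$. By \eqref{eq:relation},
\[
\sum_p\bigl(1-\psi(\omega(p))\bigr)\log p=\log n+O(L^5).
\]
Hence some further prime $q$ has $\psi(\omega(q))\neq1$ and
$\log q\gg e^L/L^2$. Let $P$ be the set of labelled primes other than
$q,p_1,\ldots,p_d$.

Put $T_j=\lceil\log\log p_j\rceil$, $T_0=L$ and $T_{d+1}=0$. For $0\leq j\leq d$,
cut $(T_{j+1}/L,T_j/L]$ into $R$ equal layers with space $W_j$. Place $p$ in the
layer containing $(\log\log p)/L$; its label lies in the space of that layer.
Let $L\nu_i(\omega)$ be the number of $p\in P$ in the $i$-th layer with label
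$\omega$. This defines $S(n)$. There are $L^{O(1)}$ possibilities for it, and
\eqref{eq:masses} holds.

Fix $S$, $b$, the $b(d_s)$, the labels of $q,p_1,\ldots,p_d$, and a dyadic range
$X/2<n\leq X$. Fix also a subflag $\cU$ attaining $G_a(S)$. We bound $\sum1/n$
in three steps.

First, the primes $p>y$ in a nonempty layer have reciprocal sum at most
$L\ell_i+O(L^{-3})$, where $L\ell_i\geq1/R$. Since $\#P\leq L^2$,
\begin{equation}\label{eq:step1}
\sum_P\prod_{p\in P}\frac1p\ll\prod_i\frac{(L\ell_i)^{L|\nu_i|}}{(L|\nu_i|)!}
\leq e^{L-LI(S)}.
\end{equation}

Second, fix $P$. By the multinomial bound, there are at most
$\exp(L\sum\Hh_{\nu_i}(U_i))$ ways to assign the cosets $\omega(p)+U_i$. For two
labellings with the same cosets, the sums $\sum_{p\in P}\omega(p)\log p$ differ
by a vector of $U_r$. In a basis adapted to $\cU$, a basis vector first
appearing in $U_i$ has coefficient $O(L^2e^{Lc_i})$ in this difference. Modulo
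$\langle\one\rangle$, all possible sums are therefore covered by
\begin{equation}\label{eq:step2}
L^{O(1)}\exp\Bigl(L\sum_i\bigl(\Hh_{\nu_i}(U_i)+\ell_i(\dim U_i-1)\bigr)
+La(\dim U_r-1)\Bigr)
\end{equation}
balls of radius $\delta$.

Third, fix one ball. Applying $\psi$ to \eqref{eq:relation} determines
$\psi(\omega(q))\log q+\sum\log p_j$ up to $O(1)$. The range of $n$ determines
$\log q+\sum\log p_j$ up to $O(1)$. So $\log q$ lies in an interval of bounded
length, and $\sum1/q\ll L^2e^{-L}$. Given $q$, relation \eqref{eq:relation}
confines each $\log p_j$ to an interval of length $O(\delta)$. Since $p_j>y$,
the Brun--Titchmarsh inequality gives
\begin{equation}\label{eq:step3}
\sum\frac1{p_1\cdots p_d}\ll\prod_j\delta e^{-T_j}
\ll\exp\Bigl(-L\sum_i\ell_i(\dim V_i-1)-La(\dim V_r-1)\Bigr).
\end{equation}

Multiplying \eqref{eq:step1}--\eqref{eq:step3} and the sum over $q$, we obtain
$\sum1/n\ll b^{-1}L^{O(1)}e^{-LI(S)+LG_a(S)}$. Multiply by $X$, and sum over the
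dyadic ranges and the $O(\tau(b)^k)$ remaining choices.
\end{proof}

When summing over $b$, we shall use the standard estimate
$\sum_{b\leq\exp(L^5)}\tau(b)^A/b\ll_AL^{O_A(1)}$.

\section{The range \texorpdfstring{$a>\alpha$}{a > alpha}}\label{sec:above}

The preceding bounds match unless three close divisors share their large part.

\begin{proposition}\label{prop:above}
For fixed $a>0$,
\[
xe^{-L\theta_k^+(a)-o(L)}\leq E_{a,k}(x)\leq xe^{-L\min\{\theta_k^+(a),2a\}+o(L)}.
\]
\end{proposition}

\begin{proof}
For the lower bound, apply Proposition~\ref{prop:rare} with $a+\eps$ and
$T=L-3L_0$, and then Lemma~\ref{lem:couple}(ii). Let $\eps\to0$.

For the upper bound, take a regular $n$ with $k$ close divisors. Let $m$ be the
greatest number of them having the same large part.

\smallskip\noindent\textbf{Case 1.} $m=1$. Proposition~\ref{prop:first} gives
at most $xL^{O(1)}e^{-L\theta_k^+(a)}$ integers.

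\smallskip\noindent\textbf{Case 2.} $m=2$. Then $b(n)\in\mathcal B_2$, and at
least $k'=\lceil k/2\rceil$ of the large parts are distinct.
Lemma~\ref{lem:small} and H\"older's inequality give
$\sum_{b\in\mathcal B_2}\tau(b)^k/b\leq e^{-aL+o(L)}$. Apply
Proposition~\ref{prop:first} with $k'$ in place of $k$, or the trivial bound
$x/b$ if $k'=1$. We obtain at most $x\exp(-L(a+\theta^+_{k'}(a))+o(L))$
integers, which suffices by Lemma~\ref{lem:theta}(ii).

\smallskip\noindent\textbf{Case 3.} $m\geq3$. Then $b(n)\in\mathcal B_3$, and
Lemma~\ref{lem:small} gives at most $xL^{O(1)}e^{-2aL}$ integers.
\end{proof}

Case 3 can dominate. To show this we use products of consecutive integers, a
device of Erd\H{o}s and Rosenfeld \cite{ER}.

\begin{proof}[Proof of Theorem~\ref{thm:fail}]
Let $2^{d-1}<k\leq2^d$. There are $k$ subsets $A\subset\{0,\ldots,2d-1\}$ of
size $d$ with a common sum. For $k=17$, there are $20$ such subsets with sum
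$22$. For $d\geq9$, the pigeonhole principle gives at least
$\binom{2d}d/(d^2+1)\geq2^d$.

Put $Y=C(\log x)^{a/2}$ with $C$ large. For a prime $p\in(Y,3Y/2]$, let
$m_p=\prod_{i=0}^{2d-1}(p+i)$. Its $k$ divisors $\prod_{i\in A}(p+i)$ are
distinct for large $x$, and
\[
\log\prod_{i\in A}(p+i)=d\log p+\frac1p\sum_{i\in A}i+O(p^{-2}).
\]
So every multiple of $m_p$ up to $x$ lies in $\cE_{a,k}$. The primes in $(Y,p)$
do not divide $m_p$ and have reciprocal sum $o(1)$. Hence at least $x/(2m_p)$ of
these multiples are divisible by none of them. The resulting sets are disjoint
for different $p$, and therefore
\[
E_{a,k}(x)\gg\frac{xY^{1-2d}}{\log Y}=x(\log x)^{-(d-1/2)a+o(1)}.
\]
By Lemma~\ref{lem:theta}(iv), $(d-\frac12)a<\theta_k^+(a)$ when $a>2^{k+1}$.
\end{proof}

\section{The critical window}

We use Donsker's theorem and the Skorokhod representation theorem \cite{Bil}.
Since the limit $\mathbf B$ is continuous, convergence in law along a sequence
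may be realized as almost sure uniform convergence.

\begin{proposition}\label{prop:window}
If $a=\alpha+z/\sqrt{\log\log x}$ with $z$ fixed, then $E_{a,k}(x)/x\to F_k(z)$.
\end{proposition}

\begin{proof}
Let $R$ be a power of $2$.

\begin{claim}
$\limsup E_{a,k}(x)/x\leq F_k(z)$.
\end{claim}

\begin{proof}
Put $f_n=\sqrt L(N_n-\iota)$. By Lemma~\ref{lem:couple}(iii) and Donsker's
theorem, $f_{\mathbf n}$ converges in law to $\mathbf B$. Remove from
$\cE_{a,k}\cap[1,x]$ the irregular integers, those with
$b(n)\in\mathcal B_2$, and those with $G_a(S(n))<-L^{-3/4}$. By
Lemma~\ref{lem:small} and Proposition~\ref{prop:first}, we remove $o(x)$
integers. For each remaining $n$, \eqref{eq:dual} and \eqref{eq:masses} give
\[
z\leq\sum_ih_i(\pi)\bigl(f_n(c_i)-f_n(c_{i+1})\bigr)+o(1)
\]
for every multiplier $\pi$ of the flag of $S(n)$.

Suppose that, along some sequence $x\to\infty$ of remaining integers, $f_n$
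tends uniformly to a continuous $f$. On a subsequence, the systems $S(n)$ have
a common flag and converge. The limit is balanced, has order $R$, and satisfies
$G_\alpha=0$. Thus $Z_R(f)\geq z$. Skorokhod's theorem and Fatou's lemma now give
$\limsup E_{a,k}(x)/x\leq\Pp(Z_R(\mathbf B)\geq z)$. Let $R\to\infty$.
\end{proof}

\begin{claim}
$\liminf E_{a,k}(x)/x\geq F_k(z)$.
\end{claim}

\begin{proof}
Fix $\gamma>0$, and put
\[
T=\lfloor L-5C_0\gamma\sqrt L\rfloor,\qquad\eps=T^{-1/2},\qquad
\Delta=4\gamma\sqrt T,\qquad z'=z+6C_0\alpha\gamma.
\]
Let $\varphi_T(u)=\eps(\#(\Pi\cap(0,\lfloor uT\rfloor])-uT)$. Let $\mathcal O$
be the open set of continuous $f$, with $f(0)=0$, such that $Z_R(f)>z'$ and
$|f(u)-f(v)|<\gamma$ whenever $|u-v|\leq1/R$.

For $f\in\mathcal O$, take $S_\eps$ from Lemma~\ref{lem:perturb}, with $z'$ in
place of $z$. The discrepancy of $\Pi\cap(0,T]$ from $S_\eps$ is
$D((0,u])=\sqrt T(\varphi_T(u)-\widetilde f(u))$, where $\widetilde f$ is linear
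on each layer and $\widetilde f(c_i)=f(c_i^*)$. As $c_i\to c_i^*$, we have
$\widetilde f(c_i)-f(c_i)\to0$ and $\|\widetilde f-f\|\leq\gamma+o(1)$. There
are at most $kR$ layers. Hence, for large $T$, the inequality
$\|\varphi_T-f\|<\gamma/(kR)$ implies that $\Pi\cap(0,T]$ $\Delta$-fits
$S_\eps$. Moreover,
\[
T+C_0\Delta\leq L',\qquad(\alpha+\eps z')T-C_0\geq aL+2L_0.
\]
By Proposition~\ref{prop:likely} and Lemma~\ref{lem:couple}(ii), the probability
that $\|\varphi_T-f\|<\gamma/(kR)$ and $\mathbf n\notin\cE_{a,k}$ is $o(1)$.

Every compact subset of $\mathcal O$ is covered by finitely many of these open
balls, and $\varphi_T$ converges in law to $\mathbf B$. It follows that
$\liminf E_{a,k}(x)/x\geq\Pp(\mathbf B\in\mathcal O)$. Since $Z_R\geq Z$,
letting $R\to\infty$ gives the lower bound $F_k(z')$. Finally, let $\gamma\to0$
and use the continuity of $F_k$.
\end{proof}

The two claims prove the proposition.
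\end{proof}

\section{The range \texorpdfstring{$0<a<\alpha$}{0 < a < alpha}}\label{sec:below}

Fix $0<a<\alpha$. If $\lambda<a/\alpha$ is a nonnegative constant and
$|\nu_i|=\lambda\ell_i$, then for a multiplier the right side of
\eqref{eq:lagrange} is at most $\lambda\alpha-a<0$. Such a constant is not
$a$-feasible, so
\begin{equation}\label{eq:thetaminus}
\theta_k^-(a)\leq Q(a/\alpha)\leq(1-a/\alpha)^2.
\end{equation}

\subsection{Bounds throughout the range}

\begin{lemma}\label{lem:below}
We have
$xe^{-L\theta_k^-(a)-o(L)}\leq x-E_{a,k}(x)\leq xe^{-c(\alpha-a)^2L+o(L)}$.
\end{lemma}

\begin{proof}
For the upper bound, put $\eta=(\alpha-a)/(4C_0\alpha)$, $\Delta=\eta L$ and
$T=\lfloor(1-2C_0\eta)L\rfloor$. By Chernoff's inequality, $\Pi\cap(0,T]$
$\Delta$-fits a fixed critical system of order $1$, except with probability
$O(L^2e^{-c\eta^2L})$. For large $x$ we have $T+C_0\Delta\leq L'$ and
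$\alpha T-C_0\geq aL+2L_0$. Now apply Proposition~\ref{prop:likely} and
Lemma~\ref{lem:couple}(ii).

For the lower bound, let $\lambda$ fail the feasibility condition at order $R$,
and put $N(u)=\int_0^u\lambda$. Say that a system is $\eta$-near $\lambda$ if
every $|\nu_i|$ is within $\eta$ of $N(c_i)-N(c_{i+1})$. By compactness, there
is $\eta>0$ such that all $\eta$-near systems of order $R$ have $G_a\leq-\eta$.

A $0$-near system of order $R'$ has $I(S)\geq I(\lambda)-O_\lambda(1/R')$,
because $\lambda$ is a step function. Also, $I$ is lower semicontinuous. We may
therefore choose a multiple $R'$ of $R$, and then $\eta'>0$, such that every
$3\eta'$-near system of order $R'$ satisfies
\[
I(S)\geq I(\lambda)-\eta/2,\qquad G_a(S)\leq-\eta.
\]
The second inequality follows by merging layers down to order $R$.

Consider the regular $n$ with $\|N_n-N\|\leq\eta'$ and
$b(n)\notin\mathcal B_2$. Prescribe the number of points of $\Pi$ on each step
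of $\lambda$, as in the proof of Proposition~\ref{prop:rare}.
Lemmas~\ref{lem:couple} and \ref{lem:small} then show that there are at least
$xe^{-LI(\lambda)-o(L)}$ such integers. By Proposition~\ref{prop:first} with
$R'$, at most $xe^{-L(I(\lambda)+\eta/2)+o(L)}$ of them lie in $\cE_{a,k}$. Take
the infimum over $\lambda$.
\end{proof}

\subsection{The exact exponent near the threshold}

An integer with a feasible distribution of prime factors may still lack close
divisors. The next lemma shows that, near the threshold, such integers do not
affect the exponent.

\begin{lemma}\label{lem:sharp}
If $\theta=\theta_k^-(a)$ is sufficiently small in terms of $k$, then
$x-E_{a,k}(x)\leq xe^{-\theta L+o(L)}$.
\end{lemma}

\begin{proof}
Choose $\eps_0\in(0,1/2)$ and $K\geq2$, depending only on $k$, such that
\[
Q(v)\leq\frac1{4C_0}\quad(|v-1|\leq\eps_0),\qquad
|v-1|\leq\frac K2Q(v)\quad(|v-1|>\eps_0).
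\]
Fix $0<\eps<\theta$. Take integers $R$ and $m$ with both $R$ and $m/R$ large in
terms of $\eps$ and $k$. Let $L''$ be the largest multiple of $m$ not exceeding
$L'$, and cut $(0,L'']$ into $m$ equal blocks. After rescaling to $[0,1]$, let
$\lambda$ be the step function whose value on a block is its number of points
of $\Pi$ divided by $L''/m$.

For any set of blocks, the probability of prescribed counts is at most
$\exp(-L''\int Q(\lambda))$, the integral being over those blocks. Counts
exceeding $L^2$ have negligible probability, so only $L^{O(m)}$ functions
$\lambda$ matter. Those with $I(\lambda)\geq\theta-\eps$ contribute at most
$e^{-(\theta-\eps)L+o(L)}$. Fix one with $I(\lambda)<\theta-\eps$. We show that
it occurs together with the failure of $\cC(L',aL+2L_0)$ with probability
$O(e^{-\theta L''})$. By Lemma~\ref{lem:couple}(ii), this is enough.

Let $\lambda'=\lambda$ where $|\lambda-1|\leq\eps_0$, and $\lambda'=1$ elsewhere.
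Put
\[
\kappa=\theta-I(\lambda')\in(\eps,\theta],\quad\Delta=K\kappa L'',\quad
s=2C_0K\kappa,\quad T=\lfloor(1-s)L''\rfloor.
\]
Then $\int|\lambda-\lambda'|\leq\frac K2(I(\lambda)-I(\lambda'))\leq K\kappa/2$.
Let $\lambda''(u)=\lambda'(uT/L'')$. We have $I(\lambda'')\leq(L''/T)I(\lambda')$
and $\int|\lambda''-1|\ll\sqrt\theta$. Since
$Q((1-2s)v)\leq Q(v)+O(s|v-1|+s^2)$ for $|v-1|\leq\eps_0$, it follows that
\[
I\bigl((1-2s)\lambda''\bigr)\leq\theta-\kappa+O_k(\kappa\sqrt\theta)<\theta.
\]
Thus $(1-2s)\lambda''$ is $a$-feasible. By Lemma~\ref{lem:basic}(iii), there is
a system $S$ of order $R$ with $|\nu_i|=\int_{c_{i+1}}^{c_i}\lambda''$ and
$G_{a/(1-2s)}(S)=0$. For large $x$,
\[
T+C_0\Delta\leq L',\qquad\frac{aT}{1-2s}-C_0\geq aL+2L_0.
\]

Any configuration with block counts $\lambda'$ fits $S$ with error
$O(L''/R+RL''/m)\leq\Delta/2$. One with counts $\lambda$ differs from such a
configuration by at most $\Delta/2$ points, and so $\Delta$-fits $S$.

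Take $J$ from Proposition~\ref{prop:likely}. Let $\mathcal A$ be the event that
the blocks not meeting $J$ have the counts prescribed by $\lambda$. The other
blocks have total length at most $2C_0\Delta$. Since
$Q(\lambda')\leq\min\{Q(\lambda),1/(4C_0)\}$, we have
$\Pp(\mathcal A)\leq\exp(-L''I(\lambda')+\Delta/2)$.
Proposition~\ref{prop:likely} bounds the required probability by
\[
C_0\exp\bigl(-L''(\theta-\kappa)-\Delta/2\bigr)\leq C_0e^{-\theta L''}.\qedhere
\]
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $a>\alpha$, Lemma~\ref{lem:theta}(i) and monotonicity give
$\theta_k^+(a)>0$. So $\cE_{a,k}$ has density zero, by
Proposition~\ref{prop:above}. For $0<a<\alpha$, it has density one, by
Lemma~\ref{lem:below}. Hence $\alpha=\alpha_k$.

Part (i) and the order of $\theta_k^+$ now follow from
Proposition~\ref{prop:above} and Lemma~\ref{lem:theta}. Part (ii) follows from
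Proposition~\ref{prop:window}, Lemma~\ref{lem:Z} and
Proposition~\ref{prop:gauss} below. Comparing the two bounds in
Lemma~\ref{lem:below} gives $\theta_k^-(a)\gg(\alpha_k-a)^2$, and
\eqref{eq:thetaminus} gives the reverse estimate. In particular,
Lemma~\ref{lem:sharp} applies when $a$ is close enough to $\alpha_k$. Together
with Lemma~\ref{lem:below}, it proves (iii).
\end{proof}

\appendix
\section{The Gaussian law for \texorpdfstring{$k\leq4$}{k at most 4}}\label{app}

The recursion below is that of \cite[Section~7]{FGK}. The thresholds it produces
agree, through \eqref{eq:MS}, with the values of $\beta_3$ and $\beta_4$
announced in the introduction of \cite{FGK}.

\begin{proposition}\label{prop:gauss}
For $k\leq4$, the variable $Z(\mathbf B)$ is centred and normal.
\end{proposition}

\begin{proof}
Take a complete flag $\cW$ and weights $1=v_1\leq\cdots\leq v_d$ with sum $v$.
On cosets meeting $\Omega$, define $\Phi(C)=0$ for cosets of $W_0$, and
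\[
\Phi(C)=v_j\log\sum_{C'}e^{\Phi(C')/v_j}
\]
for cosets of $W_j$, where $C'$ runs over the $W_{j-1}$-cosets in $C$ that meet
$\Omega$. Put $\eta_l(\mu)=\Hh_\mu(W_{l-1})-\Hh_\mu(W_l)$. By Gibbs' inequality
and induction, $\Phi_j=\Phi(W_j)$ is the maximum of
$\sum_{l\leq j}v_l\eta_l(\mu)$ over probability measures on $W_j\cap\Omega$. The
maximizer $\mu_j$ is unique modulo $W_0$. Within a $W_l$-coset $C$, it gives
$C'$ the conditional probability $e^{(\Phi(C')-\Phi(C))/v_l}$.

With $v_0=0$, give the subflag $(W_{\min(j,l)})_j$ the weight
$(v_{l+1}-v_l)/v$, for $0\leq l<d$. On the layer of $W_j$ we then have
$h=\Phi_j/v$ and $w=(v_1+\cdots+v_j)/v$. Suppose that
\begin{equation}\label{eq:weights}
\Phi_j\leq\log3+v_2+\cdots+v_j\qquad(1\leq j\leq d).
\end{equation}
By \eqref{eq:lagrange}, a balanced system on $\cW$ with $G_a=0$ then has
$a\leq(\log3-1)/v$. Note that $\Phi_1=\log3$ always.

\smallskip\noindent\emph{The principal flag.}
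Take $d=k-1$. For $k=3$ let $W_1=\{x_1=x_2\}$, and for $k=4$ let
$W_1=\{x_1=x_2,\ x_3=x_4\}$ and $W_2=\{x_3=x_4\}$. With
$\kappa=\log(2/(e-1))$, put
\[
v_2=\frac{\log(3/2)}\kappa=2.6706\ldots,\qquad
v_3=\frac{v_2}\kappa\log\frac{e\,3^{1/v_2}}{2^{1/v_2}+2}=3.8444\ldots.
\]
The recursion reads
\[
e^{\Phi_2/v_2}=3^{1/v_2}+2\cdot2^{1/v_2},\qquad
e^{\Phi_3/v_3}=e^{\Phi_2/v_3}+2\bigl(2^{1/v_2}+2\bigr)^{v_2/v_3},
\]
so equality holds in \eqref{eq:weights}. The numbers $\eta_{jl}=\eta_l(\mu_j)$
are $\eta_{11}=\log3$ and
\[
\eta_{22}=\eta_{33}\approx1.0960,\quad\eta_{21}\approx0.8423,\quad
\eta_{32}\approx1.0927,\quad\eta_{31}\approx0.4822.
\]
Put $a^*=(\log3-1)/v$, give $W_0$ length zero, and define the length
$\lambda_j$ of $W_j$ by the triangular equations
\begin{equation}\label{eq:lengths}
\sum_{j\geq l}\lambda_j(\eta_{jl}-1)=a^*\qquad(1\leq l\leq d).
\end{equation}
Multiplying by $v_l$ and summing gives $\sum\lambda_j=1$. The lengths are
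positive: they are about $(0.720,0.280)$ for $k=3$ and $(0.8586,0.0047,0.1367)$
for $k=4$. Let $S$ be the balanced system of order $R$ with these total lengths
and with measures proportional to the $\mu_j$.

Given a subflag, call $l$ \emph{missing} in layer $i$ if $W_l\leq V_i$ and
$U_i\cap W_l\leq W_{l-1}$. Exactly $\dim(V_i/U_i)$ indices are missing. For a
missing $l$ we have $(U_i+W_{l-1})\cap W_l=W_{l-1}$, so submodularity of entropy
gives $\Hh_\mu(U_i+W_{l-1})-\Hh_\mu(U_i+W_l)\geq\eta_l(\mu)$. Summing over $l$,
\begin{equation}\label{eq:missing}
\Hh_{\mu_j}(U_i)\geq\sum_{l\text{ missing}}\eta_{jl}\qquad(V_i=W_j).
\end{equation}
Each $l$ is missing on an initial segment of the layers containing $W_l$. The
partial sums of $\ell_i(\eta_{jl}-1)$ over these layers first increase, possibly
then decrease, and end at $a^*$. They are therefore positive. It follows that
$g_{a^*}(S,\cU)\geq0$, so $\alpha\geq a^*$. If $g_{a^*}(S,\cU)=0$, then each $l$
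is missing in all or none of the layers containing $W_l$, and
\eqref{eq:missing} is an equality in every nonempty layer.

\smallskip\noindent\emph{The other flags.}
Up to a permutation of the coordinates, there are no other complete flags for
$k\leq3$, and there are three for $k=4$.
\begin{enumerate}
\item $W_1=\{x_1=x_2=x_3\}$, $W_2=\{x_1=x_2\}$ and $W_3=\R^4$. The weights
$(1,v_2,4)$ give $\Phi_2=\log3+v_2$ and
$\Phi_3=4\log(e^{\Phi_2/4}+2\cdot2^{(1+v_2)/4})<7.4$.
\item $W_1=\{x_1=x_2,\ x_3=x_4\}$, $W_2=\{x_1-x_2=x_3-x_4\}$ and $d=2$. The
weights $(1,7)$ give $\Phi_2=7\log(3^{1/7}+2)<8.08$.
\item The preceding flag, followed by $\R^4$. The weights $(1,u,u)$ with
$u=3.26$ give $\Phi_2=u\log(3^{1/u}+2)<4$ and
\[
\Phi_3=u\log\bigl(3^{1/u}+4\cdot2^{1/u}+4\bigr)<7.6182<\log3+2u.
\]
\end{enumerate}
In each case \eqref{eq:weights} holds and $v\geq7.52$, whereas the principal
flag has $v=7.5151\ldots$. Hence $\alpha=a^*$, and only the principal flag and
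its permutations carry critical systems.

\smallskip\noindent\emph{Evaluation of $Z_R$.}
Merge any critical system down to order $1$, and apply \eqref{eq:lagrange} with
the principal weights. Equality must hold, and both sides vanish. This forces
$W_0$ to have length zero, the measures to be proportional to the $\mu_j$ modulo
$W_0$, and the gaps of the $d$ weighted subflags to vanish. These conditions
give \eqref{eq:lengths}, so the lengths are those of $S$.

Now let $\pi$ be any multiplier of $\cW^R$. Again both sides of
\eqref{eq:lagrange} vanish for $S$. So $\pi$ is supported on subflags with zero
gap. On each layer with $V_i=W_j$ and $j\geq1$, the measure $\mu_j$ attains
$h_i$, and $h_i=w_i+\alpha$. Let $u_l$ be the weight of the subflags in which
$l$ is missing. By the case of equality above,
\[
h_i(\pi)=\sum_{l\leq j}u_l\eta_{jl}=\alpha+\sum_{l\leq j}u_l.
\]
Since $\eta_{jj}\neq1$, these equations force $u_l=v_l/v$, and so
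$h_i(\pi)=\Phi_j/v$. Thus $Z_R$ is linear and independent of $R$, and
$Z(\mathbf B)$ is centred and normal with variance
\[
\frac1{v^2}\sum_{j=1}^{k-1}\lambda_j\bigl(\log3+v_2+\cdots+v_j\bigr)^2.
\]
This is $(\log3)^2$ for $k=2$, about $0.360$ for $k=3$, and about $0.160$ for
$k=4$.
\end{proof}

\end{document}
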